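# Real Gromov–Witten theory in all genera: a WDVV-type relation and a Givental–Teleman formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Georgieva and Zinger proved a WDVV relation for real genus 0 Gromov–Witten invariants and derived a complete genus 0 recursion for $\mathbb P^{2m-1}$. We prove a relation of this type on the moduli space of real curves of every positive genus. It shows that the real theory in all genera is determined by its genus 0 part and the complex theory whenever some anti-invariant class is invertible in quantum cohomology. For semisimple quantum cohomology we classify the possible real theories and give a closed formula for them. For $\mathbb P^{2m-1}$ we determine all the data in this formula.

## 1. Introduction

Let $(X,\omega,\phi)$ be a compact connected real symplectic manifold of dimension $2n$, with $n$ odd, equipped with a real orientation in the sense of [GZ4]. Its real Gromov–Witten (GW) invariants count real curves through conjugate pairs of constraints.

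### Previous results

Georgieva and Zinger [GZ1] found a relation on $\mathbb R\overline{\mathcal M}_{0,3}$, lifted it to a real WDVV equation, and obtained a complete recursion for the genus 0 invariants of $\mathbb P^{2m-1}$. Later work in genus 0 includes:

- relations with real point insertions [C, CZ, ST];
- topological recursion relations [Z];
- the cohomology ring of $\mathbb R\overline{\mathcal M}_{0,l}$ [CGZ];
- a reconstruction theorem for the genus 0 real GW classes [GZ5].

Positive-genus real invariants were constructed in [GZ2]. They have been computed for special targets: projective spaces by torus localization [GZ3], local curves [GI], and $\mathbb P^1$ in work of Guidoni described in [GZ5]. The paper [GZ5] proves real versions of the Kontsevich–Manin axioms and proposes using them to find real analogues of the theorems of Givental [Gi] and Teleman [T]. To my knowledge, no reconstruction theorem of this kind in positive genus has been proved.

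### New results

Let $V=H^*(X;K)$, where $K$ is a Novikov field. Let $\eta$ be the Poincaré pairing and put $\sigma=-\phi^*$. Write
$$\Omega_{h,l}(v_1,\dots,v_l)\in H_*(\overline{\mathcal M}_{h,l}),\qquad \Lambda_{g,l}(v_1,\dots,v_l)\in H_*(\mathbb R\overline{\mathcal M}_{g,l})$$
for the complex and real GW classes, with the weights specified in §2.3. Throughout, real curves carry $l\ge1$ conjugate pairs of marked points, and $g+l\ge 2$. The numerical invariants are the degrees, denoted $\deg$, of the $H_0$-components. Let $*$ be the quantum product defined by $\Omega$.

The classes $\Lambda$ form a *real extension* of $\Omega$ (Definition 2.1). Theorems A and B hold for abstract real extensions.

**Theorem A.** *Suppose that some even class $b\in V$ with $\sigma b=b$ is invertible for $*$. Then two real extensions of $\Omega$ that agree in genus $0$ agree in every genus. In particular, all real GW classes of $X$ are determined by the complex ones and the real ones of genus $0$.*

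Semisimplicity is not assumed, and odd cohomology is allowed. For example, the theorem applies to any real-oriented $\mathbb P^1\times Y$ with a product involution. It rests on Proposition 3.3, the positive-genus counterpart of the relation of [GZ1].

Now suppose that $V$ is purely even and $(V,*)$ is semisimple. Teleman's theorem writes $\Omega$ as a sum over stable graphs, with certain classes $\Omega^0$ at the vertices, $R^{-1}(\psi)$ on the legs, and
$$E(z,w)=\frac{\eta^{-1}-(R^{-1}(z)\otimes R^{-1}(w))\,\eta^{-1}}{z+w}\tag{1.1}$$
on the edges; see §5.1. Define
$$E^{\mathbb R}(z,w)=E(z,w)+(1\otimes\sigma)E(z,-w),$$
$$\mathcal D=\Big\{D(z)=\sum_{k\ge0}D_kz^k\in V[[z]]:\ \sigma D(-z)=D(z)\Big\}.$$

**Theorem B.** *If $V$ is purely even and $(V,*)$ is semisimple, the real extensions of $\Omega$ are in bijection with $\mathcal D$. The extension corresponding to $D$ is given explicitly by (5.2) and (5.3). If $\sigma v_a=v_a$ for all $a$, then*
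$$\deg\Lambda_{g,l}(v)=\sum_{2h+k=g+1}\ \sum_{\Gamma\in G_{h,l+k}}\frac{2^{\,l-|\mathrm{Vert}\,\Gamma|}}{k!\,|\mathrm{Aut}\,\Gamma|}\,\mathrm{Cont}_\Gamma\;-\;2^{l-1}\deg\Omega_{\frac{g+1}2,l}(v).\tag{1.2}$$
*Here $G_{h,l+k}$ is the set of stable graphs of genus $h$ with $l+k$ legs, and the last term is omitted for even $g$. The number $\mathrm{Cont}_\Gamma$ is the degree of the class obtained by placing*

- *$\Omega^0$ at each vertex and $E^{\mathbb R}(\psi',\psi'')$ on each edge;*
- *$R^{-1}(\psi)v_a$ on the $a$-th leg, for $a\le l$;*
- *$R^{-1}(\psi)D(\psi)$ on each of the other $k$ legs.*

If $\sigma v_a=-v_a$ for some $a$, the degree is zero by axiom (R1) below. Thus (1.2) gives all the degrees.

**Theorem C.** *Let $X=\mathbb P^{2m-1}$ with either standard involution, and let $H$ be the hyperplane class. Let $\nu=\pm1$ be the sign of the real line through a conjugate pair of points. Put $a=\nu q$ for odd $m$ and $a=\sqrt{-1}\,\nu q$ for even $m$. Then the real GW classes of $X$ in all genera are given by Theorem B with*
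$$D(z)=a\sum_{k\ge0}\ \prod_{j=0}^{k}\Big(\frac12-\Big\lceil\frac{j}{2m}\Big\rceil\Big)\,H^{-k-1}z^k .\tag{1.3}$$
*The powers are taken in the quantum ring $K[H]/(H^{2m}-(-1)^mq^2)$.*

The genus 0 case of Theorem C solves the recursion of [GZ1] in terms of complex invariants.

Comparing genus 1 with genus 0 gives a further consequence. Let $\mu$ act on $H^{2p}(X)$ as multiplication by $p-n/2$.

**Corollary D.** *If $H^{\rm odd}(X;\mathbb Q)=0$ and $(V,*)$ is semisimple, then*
$$\eta\big(c_1(X),D_0*D_0\big)=\tfrac12\operatorname{tr}(\phi^*\mu).$$
*If $\operatorname{tr}(\phi^*\mu)\neq0$, then $X$ has a nonzero real genus $0$ invariant of nonzero degree.*

Real point insertions are not considered in this paper.

## 2. Setting

### 2.1. Complex theories

Let $K$ be an algebraically closed field of characteristic 0. All (co)homology has coefficients in $K$.

Let $\Omega$ be a cohomological field theory (CohFT) with unit on $(V,\eta,1)$; see [P]. By Poincaré duality we regard its values as homology classes. The space $V$ may be $\mathbb Z/2$-graded. In that case all maps preserve parity and Koszul signs are understood.

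Write $\eta^{-1}=\sum_i\gamma_i\otimes\gamma^i$. An insertion $v\psi^k$ means that we insert $v$ and cap with the $k$-th power of the cotangent class at that point. All cotangent classes live on moduli spaces of curves.

Let $\mathfrak c:\overline{\mathcal M}_{h,l}\to\overline{\mathcal M}_{h,l}$ be complex conjugation. We assume that $V$ carries an involution $\sigma$ such that
$$\eta(\sigma u,\sigma v)=-\eta(u,v),\qquad \mathfrak c_*\Omega_{h,l}(v_1,\dots,v_l)=\Omega_{h,l}(\sigma v_1,\dots,\sigma v_l).\tag{2.1}$$

### 2.2. Real extensions

For a nonempty finite set $A$, let $\mathcal R_A$ be the orbifold of possibly disconnected stable real curves with conjugate pairs of marked points $a^+,a^-$, $a\in A$. We require every connected component to carry a marked point.

Such a curve is a disjoint union of *pieces*. A piece is either a connected real curve or a *doublet* $C\sqcup\overline C$ with $C$ connected. The connected curves of genus $g$ form the compact orbifold $\mathbb R\overline{\mathcal M}_{g,A}$, which includes all topological types of involutions. A homology class on $\mathcal R_A$ means a class on each of its components.

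Let $\psi_a$ be the cotangent class at $a^+$. The cotangent class at $a^-$ is then $-\psi_a$.

Let $\xi$ be the map that glues $x^+$ to $y^+$ and $x^-$ to $y^-$. Its domain is the union of the components of $\mathcal R_{A\sqcup\{x,y\}}$ on which the glued curve lies in $\mathcal R_A$. This domain parametrizes curves in $\mathcal R_A$ with a chosen non-real node and an ordering of its branches.

The map $\xi$ is an immersion. Its normal bundle is the complex line bundle of smoothings of the node $x^+=y^+$, with Euler class $-\psi_x-\psi_y$. We therefore have Gysin maps $\xi^!$ in homology and $\xi_!$ in cohomology, and
$$(\xi_!\alpha)\cap u=\xi_*(\alpha\cap\xi^!u).$$

**Definition 2.1.** A *real extension* of $\Omega$ is a collection of maps $\Lambda_A:V^{\otimes A}\to H_*(\mathcal R_A)$ with the following properties.

- **(R1)** The maps are equivariant under relabelling of $A$. Interchanging $a^+$ and $a^-$ corresponds to replacing $v_a$ by $\sigma v_a$.
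- **(R2)** On a product of moduli spaces of pieces, $\Lambda_A$ is the product of the classes of the pieces.
- **(R3)** $\xi^!\Lambda_A(v)=\Lambda_{A\sqcup\{x,y\}}(v,\eta^{-1})$.
- **(R4)** On the doublets $C\sqcup\overline C$ with all $a^+$ on a curve $C$ of genus $h$, we have $\Lambda_A=\Omega_{h,A}$.

The component of $\Lambda_A$ on $\mathbb R\overline{\mathcal M}_{g,A}$ is denoted $\Lambda_{g,A}$.

### 2.3. Input from Gromov–Witten theory

Consider the Novikov ring over $\mathbb C$ of the group $\{B\in H_2(X;\mathbb Z)/\text{torsion}:\phi_*B=-B\}$. It is a domain, and we let $K$ be an algebraic closure of its fraction field. Let $L$ be the line bundle belonging to the real orientation. Put $\kappa_g=\sqrt{-1}$ if $g$ is even and $n\equiv3\pmod 4$, and $\kappa_g=1$ otherwise.

To define $\Omega$ and $\Lambda$, cap the virtual classes with $\prod_a\mathrm{ev}_a^*v_a$ and push forward to the moduli of curves. Then sum over degrees with the following weights:

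- $(-1)^{\langle c_1(L),\phi_*\beta\rangle}q^{\beta-\phi_*\beta}$ for complex maps of degree $\beta$;
- $\kappa_g\,q^B$ for real maps of degree $B$ and arithmetic genus $g=1-\chi(\mathcal O)$.

We use the orientations of [GZ4, Theorem 1.2]. By that theorem and [GZ4, §3], they have the following properties.

1. Interchanging the points of a conjugate pair reverses the orientation.
2. For a disjoint union of real domains of genera $g_1$ and $g_2$, the orientation is $(-1)^{\frac{n-1}2(g_1-1)(g_2-1)}$ times the product orientation.
3. For a doublet with all $a^+$ on a half of degree $\beta$, the orientation is $(-1)^{\langle c_1(L),\phi_*\beta\rangle}$ times the complex orientation.
4. The immersion that identifies two conjugate pairs of points of a possibly disconnected real map respects the orientations, when its normal bundle has the complex orientation.

The first three properties give (R1), (R2) and (R4); the factor $\kappa_g$ absorbs the sign in the second. The fourth gives genus reduction and splitting at a conjugate pair of nodes (see [GZ5, Theorem 1.2]), which in homological form is (R3).

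The first identity in (2.1) holds because $\phi$ reverses the orientation of $X$. The second follows from (R1) and (R4), together with the unit axiom when $l=0$. So the real GW classes form a real extension.

In §6 we also use the divisor equation, the usual description of the virtual class of constant maps, and the formula $(1-g)(n-3)+2l+\langle c_1(X),B\rangle$ for the virtual dimension [GZ5]. Nothing else about real virtual classes is needed.

## 3. A relation in every positive genus

Let $A^\pm=\{a^+,a^-:a\in A\}$, and let $F:\mathbb R\overline{\mathcal M}_{g,A}\to\overline{\mathcal M}_{g,A^\pm}$ forget the involution. Let $\iota:B\to\overline{\mathcal M}_{g,A^\pm}$ be the gluing map of a boundary divisor.

The fibre product of $F$ and $\iota$ parametrizes real curves with a chosen node of the given type and an ordering of its branches. It is a disjoint union $B^{\rm nr}\sqcup B^{\rm re}$, according to whether the chosen node is non-real or real. The space $B^{\rm nr}$ is a union of components of the domain of $\xi$. Let $F':B^{\rm nr}\to B$ be the projection.

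The next lemma says that real nodes do not contribute. A genus 0 instance of this phenomenon is [GZ1, Lemma 6.2].

**Lemma 3.1.** *For $\alpha\in H^*(B)$ we have $F^*\iota_!\alpha=\xi_!F'^*\alpha$.*

*Proof.* In local charts, $F$ is the inclusion of the real locus of the Kuranishi space. The corresponding branch of $\iota$ is $\{t=0\}$, where $t$ smooths the chosen node.

If the node is non-real, $t$ is a free complex coordinate on the real locus. The intersection is then transverse, with the complex normal orientation.

If the node is real, $t$ can be chosen to restrict to a real coordinate. The intersection is then clean of real codimension one, so the excess bundle is a real line bundle. Its twisted Euler class is 2-torsion and hence vanishes over $K$.

The clean intersection formula now gives the claim. ∎

Call $T\subset A^\pm$ *admissible* if $|T|\ge2$, $T\cap\overline T=\emptyset$, and either $g\ge1$ or $T\cup\overline T\ne A^\pm$. Let $A_T$ be the set of pairs not meeting $T$. Attaching a rational tail marked by $T$, together with its conjugate, gives the following restriction of $\xi$:
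$$\xi_T:\overline{\mathcal M}_{0,T\sqcup\{x\}}\times\mathbb R\overline{\mathcal M}_{g,A_T\sqcup\{y\}}\longrightarrow\mathbb R\overline{\mathcal M}_{g,A}.$$
Put $Z_T=\xi_{T!}1$. Then $Z_{\overline T}=-Z_T$, because the two normal orientations are opposite. The axioms give
$$Z_T\cap\Lambda_{g,A}(v)=\sum_i\xi_{T*}\big(\Omega_0(v_T,\gamma_i)\times\Lambda_g(\gamma^i,v_{A_T})\big),\tag{3.1}$$
where $v_T$ consists of $v_a$ for $a^+\in T$ and $\sigma v_a$ for $a^-\in T$.

**Lemma 3.2.** *Suppose that $|T|\ge2$ and that either $g\ge1$ or $T\cup\overline T\neq A^\pm$. The complex divisor of curves with a rational tail marked by $T$ pulls back under $F$ to $Z_T$ if $T$ is admissible, and to $0$ otherwise.*

*Proof.* By Lemma 3.1 we need only consider tails cut off by a non-real node. Such a tail and its conjugate are cut off by distinct separating nodes. So they are strictly nested, or they cover the curve, or they are disjoint.

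The involution excludes the first case. The second forces $g=0$ and $T\cup\overline T=A^\pm$. Hence the two tails are disjoint. Thus $B^{\rm nr}$ is the domain of $\xi_T$ if $T$ is admissible, and is empty otherwise. ∎

Let $g\ge1$, and fix an element $1\in A$. For $j\in A\setminus\{1\}$ define
$$\delta_j=\sum_{\substack{T\text{ admissible},\ 1^+\in T\\ j^+\in T\text{ or }j^-\in T}}Z_T\ \in H^2(\mathbb R\overline{\mathcal M}_{g,A}).$$
Let $s_+$ and $s_-$ be the two sections of the universal curve $\overline{\mathcal M}_{g,\{1^+,1^-,j^+\}}\to\overline{\mathcal M}_{g,\{1^+,1^-\}}$. Lemma 3.2 and the identity $Z_{\overline T}=-Z_T$ show that
$$\delta_j\ \text{ is the pullback of }\ [s_+]-[s_-].\tag{3.2}$$

Normalizing a conjugate pair of nodes of a connected real curve of genus $g$ produces one of the following:

- a connected real curve of genus $g-2$;
- a doublet;
- two connected real curves whose genera add up to $g-1$;
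- a connected real curve of genus $g-2h$ and a doublet whose halves have genus $h$.

Call a component of the domain of $\xi$ *genus-lowering* unless it is of the last type with $h=0$. On a genus-lowering component, every connected real piece has genus less than $g$.

**Proposition 3.3.** *Let $g\ge1$ and $N\ge6g-1$, and let $j_1,\dots,j_N\in A\setminus\{1\}$ be distinct. Then*
$$\delta_{j_1}\cdots\delta_{j_N}=\xi_!\alpha$$
*for a cohomology class $\alpha$ supported on the genus-lowering components.*

*Proof.* We work on fibre powers of the universal curve, as in Looijenga's vanishing theorem [L].

Let $\mathcal C^N\to\mathcal M_{g,2}$ be the $N$-th fibre power of the universal curve over the moduli of smooth curves. Each of the $N$ pullbacks of $[s_+]-[s_-]$ restricts to zero on the fibres. It therefore lies in the first step of the Leray filtration. This filtration is multiplicative, and $N>\dim_{\mathbb R}\mathcal M_{g,2}=6g-2$. Hence the product of the $N$ classes vanishes. (One may first pass to a finite manifold cover of $\mathcal M_{g,2}$, which is injective on rational cohomology.)

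Let $W\subset\overline{\mathcal M}_{g,A^\pm}$ be the preimage of $\mathcal M_{g,\{1^+,1^-\}}$. The points $j_1^+,\dots,j_N^+$ define a map $W\to\mathcal C^N$. So the product of the $N$ pullbacks of $[s_+]-[s_-]$ to $\overline{\mathcal M}_{g,A^\pm}$ vanishes on $W$.

By Deligne's theorem [D, Corollaire 8.2.8], which applies rationally to smooth proper Deligne–Mumford stacks, a class vanishing on $W$ is a sum of classes $\iota_!\alpha_\iota$. Here $\iota$ runs over the gluing maps of the boundary divisors that make up the complement of $W$.

For these divisors, the chosen node does not cut off a rational tail containing at most one of $1^+,1^-$. The corresponding spaces $B^{\rm nr}$ are therefore genus-lowering. Now apply Lemma 3.1 and (3.2). ∎

## 4. Proof of Theorem A

Let $\Lambda$ and $\Lambda'$ be real extensions that agree on connected curves of genus less than $g$, where $g\ge1$. Put $\Delta_l=\Lambda_{g,l}-\Lambda'_{g,l}$. We show that every $\Delta_l$ vanishes.

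Add $N$ auxiliary pairs to the $l$ original pairs, and let $\pi$ be the map that forgets them. Define
$$P_{l,N}(v_1,\dots,v_l)=\pi_*\big(\delta_{l+1}\cdots\delta_{l+N}\cap\Delta_{l+N}(v_1,\dots,v_l,b,\dots,b)\big)\in H_*(\mathbb R\overline{\mathcal M}_{g,l}).$$
By (R2)–(R4) and the assumption on lower genera, $\xi^!\Delta_{l+N}$ vanishes on all genus-lowering components. Proposition 3.3 gives
$$P_{l,N}=0\qquad\text{for }N\ge6g-1.\tag{4.1}$$

We now induct on $l$. Assume that $\Delta_{l'}=0$ for $1\le l'<l$. Let $\bar\psi$ be the pullback of the cotangent class at $1^+$ on $\overline{\mathcal M}_{g,\{1^+,1^-\}}$. Let $M\subset H_*(\mathbb R\overline{\mathcal M}_{g,l})$ be the $K[\bar\psi]$-submodule generated by all values of $\Delta_l$.

**Claim.** *For every $N\ge0$ we have $P_{l',N}=0$ for $1\le l'<l$, and*
$$P_{l,N}(v_1,v_2,\dots,v_l)\equiv\Delta_l\big((2b)^{*N}*v_1,v_2,\dots,v_l\big)\pmod{\bar\psi M}.$$

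*Proof.* The case $N=0$ is clear. Let $N>0$ and $l'\le l$, and assume the claim for all smaller $N$. In $P_{l',N}$, expand the last factor $\delta_{l'+N}$ as a sum of classes $Z_T$ and apply (3.1).

Each $T$ contains $1^+$ and one point of the last auxiliary pair. Suppose that it also meets $t$ other original pairs and $s$ other auxiliary pairs. By (3.2), the remaining factors restrict as follows.

- If the pair $j$ does not meet $T$, then $\xi_T^*\delta_j$ is the class $\delta_j$ of the real factor, with $y$ in the role of $1$.
- If $j^+\in T$, the map to the universal curve lands in $s_+$. So $\xi_T^*\delta_j=-\bar\psi$.
- If $j^-\in T$, the map lands in $s_-$. So $\xi_T^*\delta_j$ is the pulled-back cotangent class at $1^-$, which again equals $-\bar\psi$.

Since $g\ge1$, the real factor remains stable when its auxiliary pairs are forgotten. The term indexed by $T$ is therefore the pushforward of
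$$\sum_i\Omega_0(v_T,\gamma_i)\times\big((-\bar\psi)^s\cap P_{l'-t,\,N-1-s}(\gamma^i,\dots)\big)$$
under a map $\overline{\mathcal M}_{0,T\sqcup\{x\}}\times\mathbb R\overline{\mathcal M}_{g,l'-t}\to\mathbb R\overline{\mathcal M}_{g,l'}$. When $t=0$, this map is the projection.

If $l'-t<l$, the term vanishes by induction. This proves the first assertion and leaves the case $l'=l$, $t=0$. In that case the terms with $s>0$ lie in $\bar\psi M$, again by induction.

Two terms have $s=t=0$. They add up to
$$P_{l,N-1}\big((b+\sigma b)*v_1,v_2,\dots\big)=P_{l,N-1}(2b*v_1,v_2,\dots).$$
The claim follows. ∎

Since $b$ is invertible, (4.1) and the claim give $M=\bar\psi M$. The class $\bar\psi$ is nilpotent, so $M=0$ and $\Delta_l=0$. Induction on $l$ and then on $g$ proves Theorem A. ∎

## 5. Proof of Theorem B

In this section $V$ is purely even and semisimple.

### 5.1. The involution and the $R$-matrix

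Let $e_i$ be the primitive idempotents and put $\theta_i=\eta(e_i,e_i)\neq0$. The topological part $\Theta$ of $\Omega$ is given by
$$\Theta_{h,S}(e_i,\dots,e_i)=\theta_i^{1-h}\,[\overline{\mathcal M}_{h,S}],$$
and it vanishes on inputs containing two different idempotents.

We use Teleman's theorem in the following form ([T]; see [PPZ, §2] and [P, §1.3], where the latter writes $R$ for our $R^{-1}$). There is a unique $R(z)=\mathrm{Id}+R_1z+\cdots$ with $R(z)R^*(-z)=\mathrm{Id}$ such that
$$\Omega_{h,S}(v)=\sum_{\Gamma\in G_{h,S}}\frac1{|\mathrm{Aut}\,\Gamma|}\,\iota_{\Gamma*}\Big(\prod_{\rm vertices}\Omega^0\Big)\big(R^{-1}(\psi)v,\ E(\psi',\psi'')^{\otimes\,\rm edges}\big).\tag{5.1}$$
Here
$$\Omega^0_{h,S}(v)=\sum_{p\ge0}\frac1{p!}\,\pi_*\Theta_{h,S\sqcup[p]}\big(v,\tau(\psi)^{\otimes p}\big),\qquad\tau(z)=z\big(1-R^{-1}(z)1\big),$$
where $[p]=\{1,\dots,p\}$ and $\pi$ forgets these $p$ points. The classes $\Omega^0$ satisfy the CohFT gluing axioms. They too vanish on inputs containing two different idempotents.

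**Lemma 5.1.**

1. *There is a fixed-point-free involution $i\mapsto\bar i$ such that $\sigma e_i=-e_{\bar i}$ and $\theta_{\bar i}=-\theta_i$.*
2. *We have $\sigma R(-z)\sigma=R(z)$ and $(\sigma\otimes\sigma)E(-z,-w)=E(z,w)$. The classes $\Omega^0$ satisfy (2.1).*

*Proof.* (1) On $\overline{\mathcal M}_{0,3}$, (2.1) gives $\sigma u*\sigma v=-\sigma(u*v)$. So $-\sigma$ is an algebra automorphism. It fixes $1$ and permutes the $e_i$. As it negates $\eta$, we have $\theta_{\bar i}=-\theta_i$, which forces $\bar i\ne i$.

(2) Conjugation multiplies $[\overline{\mathcal M}_{h,S}]$ by $(-1)^{3h-3+|S|}$. By (1), $\Theta$ therefore satisfies (2.1).

Apply $\mathfrak c_*$ to (5.1) with inputs $\sigma v$. The left side becomes $\Omega_{h,S}(v)$. On the right, $\mathfrak c_*$ commutes with the gluing and forgetful pushforwards and negates each $\psi$. The result is the same graph sum with $R^{-1}(z)$, $E(z,w)$ and $\tau(z)$ replaced by
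$$\sigma R^{-1}(-z)\sigma,\qquad(\sigma\otimes\sigma)E(-z,-w),\qquad\sigma\tau(-z).$$
Since $(\sigma\otimes\sigma)\eta^{-1}=-\eta^{-1}$ and $\sigma1=-1$, these are exactly the data attached to the symplectic series $\sigma R(-z)\sigma$. Uniqueness of $R$ shows that all three are unchanged. This proves (2). ∎

Fix a set $I$ containing one index from each pair $\{i,\bar i\}$. The class $b=\sum_{i\in I}(e_i-e_{\bar i})$ satisfies $\sigma b=b$ and $b*b=1$. So Theorem A applies.

### 5.2. Doubling

Fix $D\in\mathcal D$ and put $U=R^{-1}D$. By Lemma 5.1, $\sigma U(-z)=U(z)$.

For $k\ge0$ and $\varepsilon\in\{\pm\}^A$, define $d_\varepsilon:\overline{\mathcal M}_{h,A\sqcup[k]}\to\mathcal R_A$ as follows. Take $C\sqcup\overline C$, glue each of the last $k$ points to its conjugate, and label the point $a\in C$ by $a^{\varepsilon_a}$. The result is a doublet if $k=0$. If $k>0$, it is a connected real curve of genus $2h+k-1$ with $k$ isolated real nodes.

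Let $v^\varepsilon$ be obtained from $v$ by applying $\sigma$ to each $v_a$ with $\varepsilon_a=-$. On curves with one piece, set
$$\Lambda^0_A(v)=\frac12\sum_{h,k,\varepsilon}\frac1{k!}\,d_{\varepsilon*}\,\Omega^0_{h,A\sqcup[k]}\big(v^\varepsilon,U(\psi)^{\otimes k}\big),\tag{5.2}$$
where the sum runs over the stable cases. Extend $\Lambda^0$ to all of $\mathcal R_A$ by (R2).

We have $d_\varepsilon=d_{-\varepsilon}\circ\mathfrak c$. By Lemma 5.1, the terms indexed by $\varepsilon$ and $-\varepsilon$ are therefore equal. So we may drop the factor $\frac12$ and prescribe any one of the signs $\varepsilon_a$.

**Lemma 5.2.** *$\Lambda^0$ satisfies (R1)–(R4), with $\Omega^0$ in place of $\Omega$.*

*Proof.* Only (R3) is not immediate, and it suffices to check it over curves with one piece.

The non-real nodes of $d_\varepsilon(C)$ are the nodes of $C$ and of $\overline C$. They can be smoothed by deforming $C$, so $d_\varepsilon$ is transverse to $\xi$. The chosen node lies either on $C$ or on $\overline C$. The symmetry $(C,\varepsilon)\mapsto(\overline C,-\varepsilon)$ exchanges these two cases. We may therefore drop the factor $\frac12$ and assume that the node lies on $C$.

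The gluing axiom for $\Omega^0$ then inserts $\eta^{-1}=\sum_i\theta_i^{-1}e_i\otimes e_i$ at $x$ and $y$, with $\varepsilon_x=\varepsilon_y=+$.

If the node separates $C$, we obtain the product of two copies of (5.2), written with $\varepsilon_x=+$ and $\varepsilon_y=+$ respectively. Distributing the last $k$ points turns $1/k!$ into $1/(k_1!\,k_2!)$. This is the two-piece part of $\Lambda^0(v,\eta^{-1})$.

If the node does not separate $C$, write the one-piece part of $\Lambda^0(v,\eta^{-1})$ with $\varepsilon_x=+$. We obtain exactly its terms with $\varepsilon_y=+$. The terms with $\varepsilon_y=-$ vanish, because they evaluate $\Omega^0$ on inputs containing both $e_i$ and $\sigma e_i=-e_{\bar i}$. ∎

### 5.3. The real Givental action

Let $\xi_r$ glue $r$ couples of conjugate pairs $(x_1,y_1),\dots,(x_r,y_r)$. Define
$$\Lambda^D_A(v)=\sum_{r\ge0}\frac1{4^r\,r!}\ \xi_{r*}\,\Lambda^0\Big(R^{-1}(\psi)v,\ \bigotimes_{p=1}^rE(\psi_{x_p},\psi_{y_p})\Big).\tag{5.3}$$
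The sum is finite on each component of $\mathcal R_A$.

A conjugate pair of nodes has four labellings by $(x_p,y_p)$: one chooses a node and then orders its branches. The bivector $E$ is symmetric and satisfies Lemma 5.1(2). By (R1) for $\Lambda^0$, the class pushed forward in (5.3) is invariant under changes of labelling.

**Proposition 5.3.** *$\Lambda^D$ is a real extension of $\Omega$, and*
$$\Lambda^D_{0,l}(v)=\frac12\sum_\varepsilon d_{\varepsilon*}\,\Omega_{0,l+1}\big(v^\varepsilon,D(\psi)\big).\tag{5.4}$$

*Proof.* (R1) follows from $\sigma R^{-1}(-z)=R^{-1}(z)\sigma$. (R2) follows by distributing the $r$ labels among the pieces.

For (R3) we follow the complex argument of [PPZ, §2]. In the fibre product of $\xi$ and $\xi_r$, the pair of nodes chosen by $\xi$ is either different from the $r$ labelled pairs or equal to one of them.

In the first case the intersection is transverse, and Lemma 5.2 inserts $\eta^{-1}$ at $(x,y)$.

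The second case has excess class $-\psi_x-\psi_y$. It occurs in $4r$ ways, all with the same contribution. This changes the coefficient $1/(4^rr!)$ into $1/(4^{r-1}(r-1)!)$.

Summing over $r$, we obtain (5.3) with the additional insertion
$$\eta^{-1}-(\psi_x+\psi_y)E(\psi_x,\psi_y)=\big(R^{-1}(\psi_x)\otimes R^{-1}(\psi_y)\big)\eta^{-1}.$$
This is $\Lambda^D(v,\eta^{-1})$.

For (R4), note that every partial normalization of a doublet $C\sqcup\overline C$ is a union of doublets. By labelling invariance, we may require all $x_p^+$ to lie on $C$ and multiply by $2^r$. Then (5.3) has coefficient $1/(2^rr!)$, and it is the sum (5.1) with the edges ordered and oriented.

Finally, consider genus 0. Normalizing conjugate pairs of nodes gives one connected real piece of genus 0 and some rational doublets, arranged in a tree. In (5.2), the connected piece has $h=0$ and $k=1$, so it is the double of a curve $C_0$. Attaching the doublets gives the double of a stable rational curve $C\supset C_0$.

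As before, we require all $x_p^+$ to lie on $C$ and multiply by $2^r$. For each doublet, we write (5.2) in terms of the half that lies on $C$. Only the factor $\frac12$ of the connected piece remains. For each $\varepsilon$, the resulting sum is (5.1) for $\Omega_{0,l+1}$, with last leg $U(\psi)=R^{-1}(\psi)D(\psi)$. This proves (5.4). ∎

### 5.4. Every real extension has this form

**Lemma 5.4.** *Let $l\ge2$. Suppose that two real extensions have the same classes $\Lambda_{0,l'}$ for $2\le l'<l$, and the same numbers $\deg\Lambda_{0,l}(e_i,\dots,e_i)$ for $i\in I$. Then they have the same $\Lambda_{0,l}$.*

*Proof.* Let $\Delta$ be the difference of the two maps $\Lambda_{0,l}$. Its values have even degree, and $Z_T\cap\Delta=0$ for all admissible $T$ by (3.1).

By [CGZ, Theorem 2.2], the ring $H^*(\mathbb R\overline{\mathcal M}_{0,l};\mathbb Q)$ is generated by the $Z_T$ and by degree one classes whose pairwise products vanish. So every class of positive even degree lies in the ideal generated by the $Z_T$. Hence $\Delta$ takes values in $H_0=K$. By (R1), it is symmetric and $\sigma$-invariant in each argument.

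Pull back the relation on $\mathbb R\overline{\mathcal M}_{0,3}$ given by [GZ1, Lemma 3.2(3) and Proposition 3.3]. By Lemma 3.2 above, on $\mathbb R\overline{\mathcal M}_{0,l+1}$ it reads
$$\sum_{\substack{1^+\in T\\ 2\notin A_T,\ 3\in A_T}}Z_T=\sum_{\substack{1^+\in T\\ 3\notin A_T,\ 2\in A_T}}Z_T .$$
Cap this with the difference of the two classes $\Lambda_{0,l+1}$. By (3.1), only the terms with $|T|=2$ survive. We obtain
$$\Delta\big(v_1*(v_2+\sigma v_2),v_3,\dots\big)=\Delta\big(v_1*(v_3+\sigma v_3),v_2,\dots\big).$$
Take $v_1=v_2=e_i$ and $v_3=e_j$, with $i\ne j$ in $I$. This gives $\Delta(e_i,e_j,\dots)=0$.

By $\sigma$-invariance, it suffices to evaluate $\Delta$ on idempotents indexed by $I$. The only remaining values are $\Delta(e_i,\dots,e_i)$, and these vanish by assumption. ∎

For $f\in\mathcal D$ put
$$\Phi_l(f)(v)=\tfrac12\deg\Omega_{0,l+1}\big((1+\sigma)v_1,\dots,(1+\sigma)v_l,f(\psi)\big).\tag{5.5}$$
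By (5.4), $\deg\Lambda^D_{0,l}=\Phi_l(D)$.

We have $\int_{\overline{\mathcal M}_{0,l+1}}\psi^{l-2}=1$, $(e_i-e_{\bar i})^{*l}=e_i+(-1)^le_{\bar i}$, and $\sigma D_{l-2}=(-1)^lD_{l-2}$. Hence
$$\Phi_l(D)(e_i,\dots,e_i)=\eta(e_i,D_{l-2})+\text{terms linear in }D_0,\dots,D_{l-3}.\tag{5.6}$$
The numbers $\eta(e_i,D_k)$, for $i\in I$ and $k\ge0$, are free coordinates on $\mathcal D$.

Let $\Lambda$ be any real extension. By (5.6), there is exactly one $D\in\mathcal D$ such that $\Lambda^D_{0,l}$ and $\Lambda_{0,l}$ have the same degree on $(e_i,\dots,e_i)$ for all $i\in I$ and $l\ge2$. By Lemma 5.4, the two extensions agree in genus 0. By Theorem A, they are equal. This proves the bijection.

### 5.5. The numerical formula

Assume that $\sigma v_a=v_a$ for all $a$. Add up the degrees of (5.3) over all one-piece components of arithmetic genus $g$. Besides $\mathbb R\overline{\mathcal M}_{g,l}$, there are $2^{l-1}$ doublet components when $g$ is odd. Each of these contributes $\deg\Omega_{(g+1)/2,l}(v)$.

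Now substitute (5.2) into (5.3). Regard the pieces of the normalization as vertices, the $r$ glued couples as edges, and the $k$ real nodes as additional legs. This gives a connected stable graph $\Gamma$ of genus $h$, with $2h+k=g+1$. After summing over labellings, its coefficient is
$$\frac{2^{-r-|\mathrm{Vert}\,\Gamma|}}{k!\,|\mathrm{Aut}\,\Gamma|}.$$

It remains to sum over the signs $\varepsilon$. A minus sign replaces an insertion $f(\psi)$ by $\sigma f(-\psi)$. By Lemma 5.1, each original leg receives $2R^{-1}(\psi)v_a$ and each edge receives $2E^{\mathbb R}$. This gives (1.2) and completes the proof of Theorem B. ∎

## 6. Projective spaces and genus one

We return to GW theory, with $V$ purely even and semisimple. By [T], the $R$-matrix is determined by
$$[R_{k+1},\,c_1(X)*]=(\mu+k)R_k,\qquad R_0=\mathrm{Id}.\tag{6.1}$$
It remains to find $D$.

For $b\in H^2(X;\mathbb Q)$ with $\sigma b=b$, let $\partial_b$ be the derivation of $K$ with $\partial_bq^B=\langle b,B\rangle q^B$. It acts on $V$ coefficientwise.

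**Proposition 6.1.** *The series $D$ of the real GW theory satisfies*
$$2b*D_0=\sum_i\deg\Lambda_{0,2}(b,\gamma_i)\,\gamma^i,\qquad 2b*D_{k+1}=\partial_bD_k\quad(k\ge0).$$

*Proof.* Since $\sigma(b*D_0)=-b*D_0$, formula (5.5) gives
$$\deg\Lambda_{0,2}(b,v)=\eta\big((1+\sigma)v,\,b*D_0\big)=2\eta(v,\,b*D_0).$$
This is the first identity.

For the second, take $v_a\in H^*(X;\mathbb Q)$. Let $\pi$ forget the point carrying $b$. For $k\ge1$, the cotangent class at the point carrying $D$ satisfies
$$\psi^k=\pi^*\psi^k+[s]\,\pi^*\psi^{k-1},$$
where $s$ is the divisor on which these two points collide. Also $\langle b,\beta-\phi_*\beta\rangle=2\langle b,\beta\rangle$. The complex divisor and splitting axioms therefore give
$$\Phi_{l+1}(D)(v,b)=\partial_b\big(\Phi_l(D)(v)\big)+\Phi_l\Big(2b*\frac{D-D_0}z-\partial_bD\Big)(v).$$

By the real divisor equation, the left side equals the first term on the right. So the second term vanishes for all $l\ge2$ and all $v$. The series inside it lies in $\mathcal D$, and hence it is zero by (5.6). ∎

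**Proof of Theorem C.** Here $L=\mathcal O(m)$, so a complex line has weight $Q=(-1)^mq^2$. The quantum ring $K[H]/(H^{2m}-Q)$ is semisimple.

By the dimension formula, a real genus 0 invariant $\langle H,H^c\rangle_d$ with $d>0$ vanishes unless $d=1$ and $c=2m-1$. In that case it equals $\nu$. The degree zero invariants vanish, because the moduli space is $X^\phi\times\mathbb R\overline{\mathcal M}_{0,2}$ and the integrand is pulled back from $X^\phi$.

Proposition 6.1 now gives $2H*D_0=\kappa_0\nu q=a$ and $D_k=(2H)^{-1}*\partial_HD_{k-1}$, where $\partial_H=q\,\partial/\partial q$.

The element $H^{-k}$ equals $Q^{-\lceil k/2m\rceil}$ times one of the classical basis vectors $1,H,\dots,H^{2m-1}$. Therefore
$$\partial_H\big(aH^{-k}\big)=\big(1-2\lceil k/2m\rceil\big)\,aH^{-k}.$$
Formula (1.3) follows by induction on $k$. ∎

**Proof of Corollary D.** Apply (1.2) with $(g,l)=(1,1)$ and $\sigma v=v$. The term with $h=0$ and $k=2$ is $\frac12\eta(v,D_0*D_0)$.

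The terms with $h=1$ and $k=0$ cancel against $\deg\Omega_{1,1}(v)$, except for the loop graph with edge $(1\otimes\sigma)E(0,0)$. Since $E(0,0)=\sum_iR_1\gamma_i\otimes\gamma^i$, we obtain
$$\deg\Lambda_{1,1}(v)=\tfrac12\eta(v,D_0*D_0)+\tfrac12\operatorname{tr}\big(\phi^*\circ(v*)\circ R_1\big).\tag{6.2}$$

Take $v=c_1(X)$. By the dimension formula, only degrees $B$ with $\langle c_1(X),B\rangle=0$ can contribute to the left side. For $B\ne0$, the contribution vanishes by the divisor equation. For $B=0$, the obstruction bundle has odd rank $n$, so its rational Euler class vanishes. Thus the left side of (6.2) is zero.

The operator $\phi^*$ anticommutes with $c_1*$. By (6.1),
$$\operatorname{tr}\big(\phi^*(c_1*)R_1\big)=-\tfrac12\operatorname{tr}\big(\phi^*[R_1,c_1*]\big)=-\tfrac12\operatorname{tr}(\phi^*\mu).$$
This proves the identity.

If the trace is nonzero, then $D_0\neq0$. By (5.6), some real genus 0 two-point invariant is nonzero. Its degree is nonzero, by the argument for constant maps in the proof of Theorem C. ∎

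### Numerical checks

These computations are not used in the proofs.

- For $\mathbb P^{2m-1}$, Corollary D reads $a^2=-Q$, that is, $\nu^2=1$. So it recovers the count of real lines up to sign.
- For $\mathbb P^3$ with $\nu=1$, formulas (1.3) and (5.5) give $-1$ for rational cubics through three conjugate pairs of points. For rational quintics through five pairs they give $8-4+2-1=5$. These agree with [GZ1, Table 1], where the numbers are multiplied by $(-1)^{(d-1)/2}$.
- For $\mathbb P^3$ with $\nu=1$, in genus 2 and degree 1 with one pair of points, the terms of (1.2) with $k=3$ and $k=1$ contribute $\frac1{32}$ and $-\frac7{96}$. The total $-\frac1{24}$ agrees, up to the orientation convention, with [NZ].
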